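\documentclass{amsart}

\usepackage{amssymb}

\title{Characters of Fr\'echet PI-algebras are Continuous}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{abstract}
Michael's problem asks whether the characters of a Fr\'echet algebra are automatically continuous. We give an affirmative answer for every Fr\'echet algebra, commutative or not, which satisfies a polynomial identity. In fact each homomorphism of such an algebra onto a matrix algebra is continuous, and so is each homomorphism with dense range into a semisimple Fr\'echet algebra. The proof combines a diagonal argument of the kind used for slender groups with Oka theory and central polynomials. The problem for arbitrary noncommutative algebras is not settled here.
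\end{abstract}

\maketitle

\section{Introduction}

A homomorphism from a complete object to a sufficiently rigid one is often forced to be continuous. Higman \cite{H} and Dudley \cite{D} found instances of this among groups. Corson \cite{C} isolated a mechanism behind them and applied it to torsion-free hyperbolic groups. If a homomorphism misbehaves, there are arbitrarily small elements whose images are not small. One assembles these into a single infinite expression, using operations which increase a length function on the target. The image of that expression is then longer than every integer, which is absurd.

We apply this idea to algebras. A \textbf{Fr\'echet algebra} is a complete metrizable complex algebra whose topology is given by submultiplicative seminorms, and a \textbf{character} is a homomorphism onto $\C$. Michael \cite{M} asked in 1952 whether characters of commutative Fr\'echet algebras are continuous. The question has also been studied without commutativity, notably by Dixon and Esterle \cite{DE}; see the survey \cite{E}. Affirmative solutions have been announced in \cite{L}, \cite{P1} and \cite{P2}. We neither use nor vouch for them, and the problem is described as open in \cite{E} and \cite{HKR}.

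Recall that an algebra is a \textbf{PI-algebra} if some nonzero noncommutative polynomial vanishes identically on it. Commutative algebras, matrix algebras over them, and all their subalgebras and quotients are examples. Our main result is the following.

\begin{theorem}\label{main}
Let $A$ be a Fr\'echet PI-algebra. Then every homomorphism of $A$ onto a matrix algebra $M_r(\C)$ is continuous. In particular every character of $A$ is continuous.
\end{theorem}

One cannot reduce this to the commutative case by dividing out the commutators. A discontinuous character has no evident reason to vanish on the \emph{closure} of the commutator ideal, and that ideal can be proper and dense (Section 6). Instead we show that a discontinuous homomorphism would send to $1$ a rapidly convergent series whose traces exist in the center of $A$, and we contradict the Cayley--Hamilton theorem.

This argument needs the continuity of characters on the center, which we prove in full. Here the length function is the Euclidean norm on $\C^2$, and the powers used in \cite{C} are replaced by entire maps whose values avoid large balls. The idea of bringing such maps to Michael's problem is due to Dixon and Esterle \cite{DE}. Our maps come from Kusakabe's theorem \cite{K} that the complement of a ball is an Oka manifold. The closest earlier work known to us is that of Benoist \cite{B}, who used Oka theory in a similar spirit to prove automatic continuity for Stein algebras of arbitrary dimension.

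Section 2 contains background and the diagonal argument, Section 3 constructs the entire maps, and Section 4 proves Theorem \ref{main}. In Section 5 we draw consequences, including the following extension to algebras which may contain free algebras.

\begin{theorem}\label{ext}
Suppose that a Fr\'echet algebra $A$ is topologically generated by a finite set $S$ together with a PI-subalgebra which commutes with $S$. Then every character of $A$ is continuous.
\end{theorem}

Section 6 gives two cautionary examples and states what remains open.

\section{Fr\'echet Algebras and Monotone Sequences}

In this section we fix notation, prove a lemma on left ideals, and give the diagonal argument.

Adjoining a unit preserves the hypotheses of our theorems. Indeed, if $A$ satisfies $f(x_1,\ldots,x_d)$, then its unitization satisfies the nonzero polynomial $f([x_1,y_1],\ldots,[x_d,y_d])$. So algebras are unital unless we say otherwise.

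Given a Fr\'echet algebra $A$, fix submultiplicative seminorms $p_1\leq p_2\leq\cdots$ defining its topology. Let $A_m$ be the Banach algebra obtained by completing $A/\ker p_m$. We use the same letter for an element of $A$ and for its image in $A_m$.

For a finite family, the next lemma is a theorem of Arens \cite{A}. We need a version for infinite families, with control on the coefficients.

\begin{lemma}\label{series}
Let $(s_j)_{j\in\Lambda}$ be a family in $A$. For each $j$ let $w_1(j)\leq w_2(j)\leq\cdots$ be real numbers with $w_m(j)\geq\max\{1,p_m(s_j)\}$. Suppose that for every $m$ the $s_j$ generate $A_m$ as a left ideal. Then there are $a_j\in A$, only countably many of them nonzero, such that
\[
\sum_j p_l(a_j)w_l(j)<\infty\ \text{ for all } l,\qquad\text{and}\qquad \sum_j a_js_j=1 .
\]
In particular, a finite set which generates every $A_m$ as a left ideal generates $A$ as a left ideal.
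\end{lemma}

\begin{proof}
For each $m$ pick a finite set $\Lambda_m\subseteq\Lambda$ and elements $b_{m,j}\in A_m$ with $\sum_{j\in\Lambda_m}b_{m,j}s_j=1$ in $A_m$. Put $K_m=1+\sum_{j\in\Lambda_m}\|b_{m,j}\|w_m(j)$. With all the $K_m$ fixed, approximate $b_{m,j}$ by $a_{m,j}\in A$ so closely that
\[
\sum_{j\in\Lambda_m}p_m(a_{m,j})w_m(j)\leq K_m
\]
and that $r_m=1-\sum_{j\in\Lambda_m}a_{m,j}s_j$ satisfies $p_m(r_m)\leq 2^{-m}/K_{m+1}$. For every $N$ we have
\begin{equation}\label{tel}
1-r_1\cdots r_N=\sum_{m=1}^N\ \sum_{j\in\Lambda_m}r_1\cdots r_{m-1}\,a_{m,j}s_j .
\end{equation}

Fix $l$ and let $C_l=\prod_{i<l}\max\{1,p_l(r_i)\}$. Since $p_l(r_i)\leq p_i(r_i)\leq 1$ for $i\geq l$, we get for $m>l$ that
\[
p_l(r_1\cdots r_{m-1})\leq C_l\,2^{1-m}/K_m,
\]
and therefore
\[
\sum_{j\in\Lambda_m}p_l(r_1\cdots r_{m-1}a_{m,j})\,w_l(j)\leq C_l\,2^{1-m}.
\]
Thus the series $a_j=\sum_{m:\,j\in\Lambda_m}r_1\cdots r_{m-1}a_{m,j}$ converge and satisfy the required estimate. Letting $N\to\infty$ in \eqref{tel} and rearranging an absolutely convergent series gives $\sum_j a_js_j=1$.
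\end{proof}

The following notion plays the part of the universally monotone length functions of \cite{C}. We write $\|\cdot\|$ for the Euclidean norm on $\C^2$.

\begin{definition}
A sequence of entire maps $F_n:\C^n\to\C^2$, $n\geq 0$, is \textbf{monotone} if
\begin{enumerate}
\item $F_{n+1}(z_1,\ldots,z_n,0)=F_n(z_1,\ldots,z_n)$, and
\item $\|F_n(z)\|>k$ whenever $1\leq k\leq n$ and $z_1=\cdots=z_k=1$.
\end{enumerate}
\end{definition}

Suppose that $Z$ is a commutative Fr\'echet algebra and $F:\C^n\to\C^2$ is entire. The Taylor series of $F$ converges absolutely at each $v\in Z^n$ and defines a continuous map $Z^n\to Z^2$, again denoted $F$. If $\psi$ is a continuous character then $\psi(F(v))=F(\psi(v))$, where $\psi$ is applied to each coordinate.

\begin{theorem}\label{diag}
If a monotone sequence exists, then every character of a commutative Fr\'echet algebra is continuous.
\end{theorem}

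\begin{proof}
Let $(F_n)$ be monotone and suppose that $\chi:Z\to\C$ is a discontinuous character. Then $\chi$ is unbounded on every neighborhood of $0$, so every such neighborhood contains an element $v$ with $\chi(v)=1$. By (1), we have $F_{n+1}(v_1,\ldots,v_n,v)\to F_n(v_1,\ldots,v_n)$ as $v\to 0$. We may therefore choose $v_1,v_2,\ldots$ in turn so that $\chi(v_n)=1$ and both coordinates of
\[
F_{n+1}(v_1,\ldots,v_{n+1})-F_n(v_1,\ldots,v_n)
\]
have $p_{n+1}$-seminorm at most $2^{-n}$. Let $a=(a_1,a_2)\in Z^2$ be the limit of the $F_n(v_1,\ldots,v_n)$.

Fix $k\geq 1$. The elements
\[
a_1-\chi(a_1),\quad a_2-\chi(a_2),\quad v_1-1,\ \ldots,\ v_k-1
\]
lie in $\ker\chi$, so they generate a proper ideal of $Z$. By Lemma \ref{series} they generate a proper ideal of some $Z_m$. Hence some character of the Banach algebra $Z_m$ vanishes on them. This gives a continuous character $\psi$ of $Z$ with $\psi(a)=\chi(a)$ and $\psi(v_1)=\cdots=\psi(v_k)=1$. By (2),
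\[
\|\chi(a)\|=\|\psi(a)\|=\lim_{n\to\infty}\|F_n(\psi(v_1),\ldots,\psi(v_n))\|\geq k .
\]
Since $a$ does not depend on $k$, this is a contradiction.
\end{proof}

\section{Maps Which Avoid Balls}

We now construct a monotone sequence. Let $Y_0=\C^2$, and for $k\geq 1$ let $Y_k=\{w\in\C^2:\|w\|>k\}$.

Kusakabe proved that the complement of a compact polynomially convex set in $\C^d$, $d>1$, is an Oka manifold \cite[Corollary 1.3]{K}. Thus each $Y_k$ is Oka. Combining this with the interpolation property of Oka manifolds \cite[Theorem 5.4.4]{F} gives the following.

\begin{lemma}\label{oka}
Let $X$ be a Stein manifold and $X'\subseteq X$ a closed complex subvariety. If $f:X\to Y_k$ is continuous and its restriction to $X'$ is holomorphic, then some holomorphic map $X\to Y_k$ agrees with $f$ on $X'$.
\end{lemma}

\begin{theorem}\label{mono}
A monotone sequence exists.
\end{theorem}

\begin{proof}
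Let $F_0$ be any constant, and suppose that $F_n$ has been constructed and satisfies (2). Identify $\C^n$ with the hyperplane $H=\{z_{n+1}=0\}$ of $\C^{n+1}$. For $0\leq k\leq n+1$ let
\[
L_k=\{z\in\C^{n+1}:z_1=\cdots=z_k=1\}.
\]
By descending induction on $k$ we define holomorphic maps $f_k:L_k\to Y_k$ such that $f_k=F_n$ on $L_k\cap H$ and, for $k\leq n$, $f_k=f_{k+1}$ on $L_{k+1}$.

The set $L_{n+1}$ is a single point, not in $H$, and we send it to any point of $Y_{n+1}$. Suppose that $k\leq n$ and $f_{k+1}$ is given. The maps $F_n$ and $f_{k+1}$ together define a map $f$ on
\[
X'=(L_k\cap H)\cup L_{k+1},
\]
with values in $Y_k$. By Lemma \ref{oka} it is enough to show that $f$ is holomorphic and extends to a continuous map $L_k\to Y_k$.

\textbf{Case 1}. Suppose $k=n$. Then $X'$ consists of two points of the line $L_n$. A continuous extension exists because $Y_n$ is path connected.

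\textbf{Case 2}. Suppose $k<n$. Take $\zeta=z_{k+1}-1$, $\eta=z_{n+1}$ and $u=(z_{k+2},\ldots,z_n)$ as coordinates on $L_k$, so that $X'=\{\zeta\eta=0\}$. The map $f$ is the restriction of the entire $\C^2$-valued map
\[
f(\zeta,0,u)+f(0,\eta,u)-f(0,0,u),
\]
so it is holomorphic. Moreover $X'$ is a continuous retract of $L_k$: subtract $\min\{|\zeta|,|\eta|\}$ from the moduli of both $\zeta$ and $\eta$, leaving their arguments and $u$ unchanged. Composing $f$ with this retraction gives the extension.

Finally let $F_{n+1}=f_0$. It agrees with $F_n$ on $H$ and with $f_k$ on $L_k$, which gives (1) and (2).
\end{proof}

\section{Polynomial Identities}

We recall some facts about matrices and then prove Theorem \ref{main}. Write $M_k$ for $M_k(\C)$.

The following goes back to Razmyslov \cite{Ra}; see \cite[Theorem 1.4.14]{Ro}. For $n=1$ one takes $g_1=x_1$.

\begin{lemma}\label{central}
For each $n\geq 1$ there is a multilinear polynomial
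\[
g_n=g_n(x_1,\ldots,x_{n^2},y_1,\ldots,y_q),
\]
alternating in the $x_i$, whose values on $M_n$ are scalar matrices and are not all zero.
\end{lemma}

Define
\[
h_n(a;x,y)=\frac1n\sum_{i=1}^{n^2}g_n(x_1,\ldots,ax_i,\ldots,x_{n^2},y).
\]
If $k<n$ then $\dim M_k<n^2$, so $g_n$ and $h_n$ vanish on $M_k$. On $M_n$ the polynomial $g_n$ is an alternating form of top degree in the $x_i$, and left multiplication by $a$ has trace $n\tr(a)$. This gives the familiar identity
\begin{equation}\label{absorb}
h_n(a;x,y)=\tr(a)\,g_n(x,y)\qquad\text{on } M_n .
\end{equation}

By a \textbf{continuous representation of degree $k$} we mean a continuous homomorphism of $A$ onto $M_k$. Let $J_n(A)$ be the intersection of the kernels of all continuous representations of degree at most $n$. It is a closed ideal, and $J_n(A/J_n(A))=0$.

\begin{lemma}\label{modules}
Suppose that $A$ satisfies a multilinear identity which fails in $M_{n+1}$. If a subset $T\subseteq A$ generates a proper left ideal of some $A_m$, then there are a continuous representation $\sigma$ of degree at most $n$ and a vector $\xi\neq0$ with $\sigma(T)\xi=0$.
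\end{lemma}

\begin{proof}
Choose a maximal left ideal $\mathfrak m$ of $A_m$ containing $T$, let $V=A_m/\mathfrak m$, and let $\xi$ be the class of $1$. Then $V$ is a simple Banach module, and its endomorphism ring is $\C$ by the Gelfand--Mazur theorem. If $\dim V>n$, the Jacobson density theorem gives a subalgebra of $A_m$ mapping onto $M_{n+1}$. This is impossible, since $A_m$ inherits the identity by continuity. So $\dim V\leq n$, and $A_m$ maps continuously onto $\operatorname{End}(V)$. As $A$ has dense image in $A_m$ and $\operatorname{End}(V)$ is finite dimensional, $A$ maps onto $\operatorname{End}(V)$ too.
\end{proof}

\begin{lemma}\label{radical}
If $A$ is a Fr\'echet PI-algebra, then $J_n(A)$ is contained in the Jacobson radical of $A$ for some $n$.
\end{lemma}

\begin{proof}
Linearizing, we may assume that $A$ satisfies a multilinear identity. For large $n$ it fails in $M_{n+1}$, as one sees by substituting the matrix units $e_{12},e_{23},e_{34},\ldots$ in a suitable order. Let $c\in J_n(A)$. By Lemma \ref{modules}, the element $1-c$ generates every $A_m$ as a left ideal. By Lemma \ref{series} it is left invertible in $A$. This holds for every $c$ in the ideal $J_n(A)$, so that ideal lies in the radical.
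\end{proof}

The main step is the following.

\begin{theorem}\label{degree}
Let $A$ be a Fr\'echet algebra with $J_n(A)=0$ for some $n\geq1$. Then every surjective homomorphism $\rho:A\to M_r$ is continuous.
\end{theorem}

\begin{proof}
We use induction on $n$. The continuous representations of degree at most $n$ separate the points of $A$. Hence $g_k$ vanishes on $A$ for every $k>n$. It follows that $r\leq n$ and that Lemma \ref{modules} applies to $A$. For the same reason, all values of $g=g_n$ and $h=h_n$ on $A$ lie in the center $Z$ of $A$.

The center is a commutative Fr\'echet algebra, and $\rho$ maps it to the scalars because $\rho$ is onto. By Theorems \ref{diag} and \ref{mono}, the restriction of $\rho$ to $Z$ is continuous.

\textbf{Case 1}. Suppose $r=n$, as is necessarily the case when $n=1$. Pick tuples $x,y$ in $A$ with $\rho(g(x,y))\neq0$. The map $a\mapsto h(a;x,y)$ is continuous from $A$ to $Z$, and by \eqref{absorb}
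\[
\rho(h(a;x,y))=\tr(\rho(a))\,\rho(g(x,y)).
\]
So $\tr\circ\rho$ is continuous. Each matrix entry of $\rho(a)$ has the form $\tr\rho(ab)$ for a fixed $b\in A$, and thus $\rho$ is continuous.

\textbf{Case 2}. Suppose $r<n$, and let $J=J_{n-1}(A)$. It suffices to show that $\rho(J)=0$, since the induction hypothesis then applies to $A/J$. If $\rho(J)\neq 0$ then it is a nonzero ideal of $M_r$, so there is $c\in J$ with $\rho(c)=1$.

Our first task is to replace $c$ by a rapidly convergent series. Let $\Lambda$ be the set of all tuples $j=(x,y)\in A^{n^2+q}$, and put $s_j=g(x,y)$. We claim that $1-c$ and the $s_j$ generate every $A_m$ as a left ideal. Otherwise Lemma \ref{modules} gives $\sigma$ and $\xi\neq 0$ with $\sigma(c)\xi=\xi$ and $\sigma(s_j)\xi=0$ for all $j$. Since $c\in J$ and $\sigma(c)\neq0$, the degree of $\sigma$ is exactly $n$. But then some $\sigma(s_j)$ is a nonzero scalar, a contradiction.

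Let $C$ be the sum of the absolute values of the coefficients of $g$. For $j=(x,y)$ put
\[
w_m(j)=1+C\prod_i p_m(x_i)\prod_i p_m(y_i).
\]
Then $p_m(s_j)\leq w_m(j)$, and for every $a\in A$
\begin{equation}\label{bound}
p_m(h(a;j))\leq n\,p_m(a)\,w_m(j).
\end{equation}
Apply Lemma \ref{series} to the $s_j$ and $1-c$, giving the last of these the weights $1+p_m(1-c)$. We obtain
\[
1=b(1-c)+e,\qquad e=\sum_{j\in\Lambda}a_js_j,
\]
where $\sum_jp_m(a_j)w_m(j)<\infty$ for all $m$. In particular $\rho(e)=1$.

Next we form the traces of the powers of $e$. For $1\leq l\leq n$ let
\[
t_l=\sum_{j\in\Lambda}h(e^{l-1}a_j;j).
\]
By \eqref{bound} this series converges absolutely, and all its terms lie in $Z$. Each term is killed by $\rho$, because $h$ vanishes on $M_r$. As $\rho$ is continuous on $Z$, we get $\rho(t_l)=0$.

Let $\sigma$ be a continuous representation of degree at most $n$. If its degree is less than $n$, then $\sigma(e)=0$ and $\sigma(t_l)=0$. If its degree is $n$, then each $\sigma(s_j)$ is a scalar, and \eqref{absorb} gives
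\[
\sigma(t_l)=\sum_j\tr\bigl(\sigma(e^{l-1}a_j)\bigr)\sigma(s_j)=\tr\bigl(\sigma(e)^l\bigr)\cdot 1 .
\]
By Newton's formulas and the Cayley--Hamilton theorem, there are polynomials $Q_1,\ldots,Q_n$ without constant term such that every $X\in M_n$ satisfies
\[
X^n=\sum_{l=1}^nQ_l(\tr X,\ldots,\tr X^n)\,X^{n-l}.
\]
Therefore the equation
\[
e^n=\sum_{l=1}^nQ_l(t_1,\ldots,t_n)\,e^{n-l}
\]
holds after applying any continuous representation of degree at most $n$. Since $J_n(A)=0$, it holds in $A$. Applying $\rho$ now gives $1=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\rho:A\to M_r$ be onto, and take $n$ as in Lemma \ref{radical}. As $M_r$ is simple, $\rho$ vanishes on the Jacobson radical of $A$, and so on $J_n(A)$. Apply Theorem \ref{degree} to $A/J_n(A)$.
\end{proof}

\section{Consequences}

We begin with the extension stated in the introduction.

\begin{proof}[Proof of Theorem \ref{ext}]
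Let $B$ be the PI-subalgebra, which we may take to be unital, and let $\chi$ be a character of $A$. Replacing each $s\in S$ by $s-\chi(s)$, we may assume that $S\subseteq\ker\chi$. Let $I$ be the closure of the left ideal generated by $S$.

We claim that $\chi(I)=0$. If not, pick $c\in I$ with $\chi(c)=1$. The finite set $S\cup\{1-c\}$ generates a dense left ideal of $A$, and hence generates each Banach algebra $A_m$ as a left ideal. By Lemma \ref{series} it generates $A$ as a left ideal. This is impossible, as it lies in $\ker\chi$.

We have $IS\subseteq I$ by the definition of $I$, and $IB\subseteq I$ because $B$ commutes with $S$. Since $S\cup B$ generates a dense subalgebra, $I$ is a two-sided ideal. The image of $B$ is dense in the Fr\'echet algebra $A/I$, which is therefore a PI-algebra. Now apply Theorem \ref{main} to $A/I$.
\end{proof}

\begin{corollary}
Let $A$ be a Fr\'echet PI-algebra and $B$ a semisimple Fr\'echet algebra. Every homomorphism $\theta:A\to B$ with dense range is continuous.
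\end{corollary}

\begin{proof}
The algebra $B$ has a dense PI-subalgebra, so it is a PI-algebra. By Lemma \ref{radical}, $J_n(B)=0$ for some $n$. If $\sigma$ is a continuous representation of $B$, then $\sigma\theta$ has dense range in a matrix algebra. Hence it is onto, and it is continuous by Theorem \ref{main}. These $\sigma$ separate the points of $B$, so $\theta$ has closed graph and is continuous.
\end{proof}

Michael also asked about boundedness when the algebra is not metrizable. The following deduction adapts the argument of Dixon and Fremlin \cite{DF}.

\begin{corollary}
Let $A$ be a complete Hausdorff PI-algebra whose topology is given by submultiplicative seminorms. Every homomorphism $\rho$ of $A$ onto $M_r$ takes bounded sets to bounded sets.
\end{corollary}

\begin{proof}
Let $(x_i)$ be a bounded sequence in $A$. Adding finitely many terms, we may assume that the $\rho(x_i)$ span $M_r$. Let $B_0$ be the subalgebra, not necessarily unital, generated by the $x_i$. For $b\in B_0$ let $q_k(b)$ be the supremum of $p(b)$ over the continuous submultiplicative seminorms $p$ on $A$ with $\sup_ip(x_i)\leq k$.

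Each $q_k$ is a finite submultiplicative seminorm on $B_0$, and every continuous submultiplicative seminorm on $A$ is dominated on $B_0$ by some $q_k$. So the completion $B$ of $B_0$ for the $q_k$ is a Fr\'echet PI-algebra, and the inclusion of $B_0$ extends to a homomorphism $B\to A$. Its composition with $\rho$ is onto, and hence continuous by Theorem \ref{main}. The sequence $(x_i)$ is bounded in $B$, so $(\rho(x_i))$ is bounded.
\end{proof}

\section{Two Examples and a Question}

Surjectivity cannot be dropped from Theorem \ref{main}. Let $E$ be an infinite dimensional Banach space with zero multiplication, and let $f$ be a discontinuous linear functional on $E$. Then
\[
\lambda+x\mapsto\begin{pmatrix}\lambda&f(x)\\0&\lambda\end{pmatrix}
\]
is a discontinuous homomorphism from the commutative Banach algebra $\C\oplus E$ into $M_2$.

The next example shows why one cannot simply pass to a commutative quotient. It uses a Chern class obstruction of the kind exploited by Robert and R\o rdam \cite{RR}. Let $\mathcal L_m$ be the tautological line bundle on $\C P^m$, and let $B_m$ be the Banach algebra of continuous sections of $\operatorname{End}(\C\oplus\mathcal L_m)$. The Fr\'echet algebra $A=\prod_mB_m$ satisfies all the identities of $M_2$. A partition of unity shows that each $B_m$ is generated as an ideal by its commutators. So the commutator ideal of $A$ is dense.

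This ideal is nevertheless proper. Suppose that $1=\sum_{i=1}^sb_i[x_i,y_i]c_i$, and take $m\geq 4s$. The off-diagonal entries of the $m$-th coordinates of the $x_i$ and $y_i$ form a section of $\mathcal L_m^{\oplus 2s}\oplus(\mathcal L_m^*)^{\oplus 2s}$. This bundle has nonzero top Chern class, so the section vanishes at some point. There all the $x_i$ and $y_i$ are diagonal, and we get $1=0$.

Our results do not settle the problem in full.

\begin{question*}
Is every character of an arbitrary noncommutative Fr\'echet algebra continuous?
\end{question*}

By Theorem \ref{main}, a discontinuous character would have to be continuous on every closed PI-subalgebra. It would also have to be nonzero on every closed ideal whose quotient is a PI-algebra. Dixon and Esterle \cite{DE} showed that the answer is yes if some sequence of entire maps $\C^{d_{n+1}}\to\C^{d_n}$ has empty projective limit. The monotone sequence of Section 3 does not supply such maps, since its tails depend on an unbounded number of variables.

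\begin{thebibliography}{HKR}

\bibitem[A]{A} R. Arens, \emph{Dense inverse limit rings}, Michigan Math. J. \textbf{5} (1958), 169--182.

\bibitem[B]{B} O. Benoist, \emph{Stein spaces and Stein algebras}, preprint, 2024.

\bibitem[C]{C} S. M. Corson, \emph{Torsion-free word hyperbolic groups are noncommutatively slender}, arXiv preprint, 2015.

\bibitem[DE]{DE} P. G. Dixon and J. Esterle, \emph{Michael's problem and the Poincar\'e--Fatou--Bieberbach phenomenon}, Bull. Amer. Math. Soc. \textbf{15} (1986), 127--187.

\bibitem[DF]{DF} P. G. Dixon and D. H. Fremlin, \emph{A remark concerning multiplicative functionals on LMC algebras}, J. London Math. Soc. (2) \textbf{5} (1972), 231--232.

\bibitem[D]{D} R. M. Dudley, \emph{Continuity of homomorphisms}, Duke Math. J. \textbf{28} (1961), 587--594.

\bibitem[E]{E} J. Esterle, \emph{Kaplansky's and Michael's problems: a survey}, Ann. Funct. Anal. \textbf{3} (2012), no.~2, 66--88.

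\bibitem[F]{F} F. Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.

\bibitem[H]{H} G. Higman, \emph{Unrestricted free products, and varieties of topological groups}, J. London Math. Soc. \textbf{27} (1952), 73--81.

\bibitem[HKR]{HKR} G. Huang, F. Kutzschebauch and F. Rong, \emph{Non-Runge Fatou--Bieberbach domains in Stein manifolds with the density property and non-tame families of Stein structures}, arXiv:2603.04903.

\bibitem[K]{K} Y. Kusakabe, \emph{Oka properties of complements of holomorphically convex sets}, Ann. of Math. (2) \textbf{199} (2024), 899--917.

\bibitem[L]{L} M. Laayouni, \emph{La r\'eponse affirmative au probl\`eme de Michael}, Bull. Belg. Math. Soc. Simon Stevin \textbf{8} (2001).

\bibitem[M]{M} E. A. Michael, \emph{Locally multiplicatively-convex topological algebras}, Mem. Amer. Math. Soc. \textbf{11} (1952).

\bibitem[P1]{P1} S. R. Patel, \emph{On an affirmative solution to the non-commutative Michael's problem, with applications to automatic continuity theory}, arXiv:2006.11134.

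\bibitem[P2]{P2} S. R. Patel, \emph{On an affirmative solution to Michael's problem, with applications to automatic continuity theory}, arXiv:2610.39260.

\bibitem[Ra]{Ra} Yu. P. Razmyslov, \emph{On a problem of Kaplansky}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{37} (1973), 483--501.

\bibitem[RR]{RR} L. Robert and M. R\o rdam, \emph{Divisibility properties for $C^*$-algebras}, Proc. London Math. Soc. (3) \textbf{106} (2013), 1330--1370.

\bibitem[Ro]{Ro} L. H. Rowen, \emph{Polynomial identities in ring theory}, Academic Press, 1980.

\end{thebibliography}

\end{document}
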